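\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{const}[thm]{Construction}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\bS}{\mathbb S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cU}{\mathcal U}
\newcommand{\tH}{\widetilde H}
\newcommand{\bmu}{\boldsymbol\mu}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
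\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\ord}{ord}

\title{GIT quotients as K-moduli spaces of Fano varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a product of a finite group, a torus and special linear groups. We prove that for every representation $V$ of $G$, the GIT quotient $\PP(V)\git G$, if non-empty, is a connected component of a K-moduli space of Fano varieties. In particular, every projective toric variety and the GIT moduli space of hypersurfaces of any degree occur as such components, and some components are not stably rational.
\end{abstract}

\maketitle

\section{Introduction}

K-polystable Fano varieties of dimension $n$ and volume $\mathrm v$ are parametrized by a projective scheme $M_{n,\mathrm v}$, the K-moduli space. Its construction was completed in \cite{LXZ22}, see \cite{Xu25} for a full account. Many of the components that are known explicitly are GIT quotients. This is the case for del Pezzo surfaces of degree four and three \cite{MM93,OSS16}, intersections of two quadrics \cite{SS17}, and cubic threefolds and fourfolds \cite{LX19,Liu22}. The one-dimensional components for smooth Fano threefolds are described in \cite{AC+}. Locally, $M_{n,\mathrm v}$ can be reducible or non-reduced \cite{KP21}, even at K-stable points \cite{PV26}, while it is of klt type at points corresponding to Fano manifolds \cite{BGLM24}.

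These results start with a family of Fano varieties and describe its moduli space. We consider the inverse problem, in the spirit of \cite{Vak06}: \emph{which projective varieties are connected components of K-moduli spaces of Fano varieties?} If one adds a boundary with a small coefficient, then K-stability of pairs recovers GIT stability of hypersurfaces \cite{GMS21,ADL24}. This was recently extended to linear systems \cite{AH26}. For Fano varieties without boundary we know of no general existence theorem. For instance, it appears to have been open whether the GIT moduli space of hypersurfaces of arbitrary degree occurs, or whether every projective toric variety does. Our main result answers these questions.

\begin{thm}[Theorem \ref{thm:main}]\label{thm:intro}
Let $G=\Gamma\times T\times \SL_{n_1}\times\cdots\times\SL_{n_r}$, where $\Gamma$ is a finite group and $T$ is a torus. Let $V$ be a finite dimensional representation of $G$ with $\C[V]^G\ne\C$. Then
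\[
\PP(V)\git G=\Proj \C[V]^G
\]
is isomorphic, as a scheme, to a connected component of $M_{n,\mathrm v}$ for some $n$ and $\mathrm v$. The K-moduli stack is smooth over this component.
\end{thm}

The proof has two independent steps. The first treats forms that are invariant under a finite group. Let $H\lhd H^+$ be finite subgroups of $\GL(U)$, let $W=(\Sym^dU)^H$, and let $Z_1$ be the centralizer of $H$ in $\SL(U)$.

\begin{thm}[Theorem \ref{thm:forms}]
If $(U,H,H^+,d)$ is admissible (Definition \ref{def:adm}), then $\PP(W)\git H^+Z_1$ is a connected component of some $M_{n,\mathrm v}$.
\end{thm}

The Fano variety attached to $F\in W$ is a quotient of an affine hypersurface $uv=F$. It carries a $\Gm$-action, which reduces its K-stability to that of a pair $(\PP^{N-1},c\{F=0\})$ with $c$ as small as we wish. Reductions of this kind were established by Wang \cite[Theorem 1.6]{Wan24}, and closely related conic bundles were studied in \cite{CD+}. The finite group is recorded in the singularities of the quotient, so that every deformation preserves the symmetry of $F$.

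The second step is representation theoretic. We show that every quotient in Theorem \ref{thm:intro} has the form $\PP(W)\git H^+Z_1$.

\begin{cor}\label{cor:intro}
Each of the following varieties, if non-empty, is a connected component of a K-moduli space of Fano varieties:
\begin{enumerate}
\item any normal projective toric variety;
\item the GIT moduli space of hypersurfaces, or of linear systems of hypersurfaces, of any degree and dimension;
\item any moduli space of semistable representations of an acyclic quiver;
\item the quotient $\PP(V)/\Gamma$, for any representation $V$ of a finite group $\Gamma$.
\end{enumerate}
Moreover, every toric singularity and every finite quotient singularity appears on a K-moduli space of Fano varieties, and some connected components are unirational but not stably rational.
\end{cor}

\begin{rmk}
Our Fano varieties are singular, have large dimension, and have infinite automorphism groups. We identify the good moduli space, and we do not claim that the stack is $[\PP(V)^{ss}/G]$. The method does not cover groups with simple factors of type other than $A$.
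\end{rmk}

Section \ref{sec:prelim} recalls the results that we quote. In Section \ref{sec:forms} we construct the Fano varieties and determine their moduli. The main theorem is proved in Section \ref{sec:real}, and Corollary \ref{cor:intro} in Section \ref{sec:app}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations and Conventions}
We work over $\C$. A \emph{Fano variety} is a projective klt variety $X$ with $-K_X$ ample. We write $\bmu_n$ for the group of $n$-th roots of unity, $a_\pm=\max\{\pm a,0\}$, and $|\mu|$ for the sum of the entries of a vector $\mu$. A vector in a representation of a reductive group is \emph{semistable} if its orbit closure does not contain $0$. It is \emph{polystable} if it is non-zero and its orbit is closed.

\subsection{K-stability}
Let $(X,\Delta)$ be a log Fano pair. A \emph{divisorial valuation} is a positive rational multiple of $\ord_E$, for a prime divisor $E$ over $X$. For such a valuation $\nu$ and an ample $\Q$-divisor $L$, let $S(L;\nu)$ be the expected vanishing order \cite{BJ20}. It is the limit, as $j\to\infty$, of the average of $\nu(s)/j$ over a basis of $H^0(X,jL)$ compatible with $\nu$. Put
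\[
\beta_{X,\Delta}(\nu)=A_{X,\Delta}(\nu)-S(-K_X-\Delta;\nu),
\]
where $A_{X,\Delta}$ is the log discrepancy. All these invariants are zero for the trivial valuation.

A one-parameter subgroup of $\Aut(X,\Delta)$ grades the anticanonical ring, and taking the lowest weight of a section defines a valuation on $\C(X)$. We call its positive rational multiples \emph{weight valuations}.

\begin{thm}[\cite{LX14,Li17,Fuj19}, {\cite[Theorem 4.1]{BX19}}, {\cite[Theorem 1.1]{Zhu21}}]\label{thm:val}
Let a reductive group $\mathbb G$, possibly trivial, act on a log Fano pair $(X,\Delta)$. The pair is K-semistable if and only if $\beta_{X,\Delta}(\nu)\ge0$ for all $\mathbb G$-invariant divisorial valuations $\nu$. It is K-polystable if and only if, in addition, every such $\nu$ with $\beta_{X,\Delta}(\nu)=0$ is a weight valuation.
\end{thm}

\begin{thm}[{\cite[Theorem 1.2]{LZ22}}]\label{thm:finite}
Let $X'\to X$ be a finite Galois morphism of Fano varieties which is \'etale in codimension one. Then $X'$ is K-semistable (resp.\ K-polystable) if and only if $X$ is.
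\end{thm}

\begin{thm}[{\cite[Theorem 1.4]{ADL24}}]\label{thm:ADL}
For $N,d\ge2$ there is $c_1(N,d)>0$ with the following property. Let $0<c<c_1(N,d)$ be rational. If a form $F$ of degree $d$ in $N$ variables is semistable (resp.\ polystable) for $\SL_N$, then $(\PP^{N-1},c\{F=0\})$ is a K-semistable (resp.\ K-polystable) log Fano pair.
\end{thm}

We also need Luna's criterion.

\begin{thm}[\cite{Lun75}]\label{thm:Luna}
Let a reductive group $\mathbb G$ act on an affine variety, and let $x$ be a point fixed by a finite subgroup $H\subseteq\mathbb G$. Then $\mathbb Gx$ is closed if and only if the orbit of $x$ under the centralizer of $H$ in $\mathbb G$ is closed.
\end{thm}

\subsection{K-moduli}
Let $\cM_{n,\mathrm v}$ be the stack of flat families of K-semistable Fano varieties of dimension $n$ and volume $\mathrm v$ which satisfy Koll\'ar's condition. This means that the reflexive powers of the relative canonical sheaf commute with base change. The stack is algebraic of finite type and has a projective good moduli space $\varpi:\cM_{n,\mathrm v}\to M_{n,\mathrm v}$. Its closed points are the K-polystable Fano varieties \cite{Xu25}.

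We use the following properties of good moduli spaces \cite{Alp13}. The map $\varpi$ is surjective and closed. The fiber over a closed point contains exactly one closed point of the stack. The good moduli space of a smooth stack is normal.

\section{Fano varieties attached to invariant forms}\label{sec:forms}

Let $U$ be a vector space of dimension $N$ and let $H\lhd H^+$ be finite subgroups of $\GL(U)$. Let $Z$ be the centralizer of $H$ in $\GL(U)$, and put
\[
Z_1=Z\cap\SL(U),\qquad W=(\Sym^dU)^H,\qquad Q=\Proj\C[W]^{H^+Z_1}.
\]
Let $W^{ss}\subseteq W$ be the set of $Z_1$-semistable forms. Since $Z=\C^*\cdot Z_1$, the map $W^{ss}\to Q$ is a good quotient by $H^+Z$. Each of its fibers contains a $Z_1$-polystable form.

\begin{defi}\label{def:adm}
We call $(U,H,H^+,d)$ \emph{admissible} if $N\ge4$, $d$ is positive and even, $Q\neq\emptyset$, and $U\not\cong U\otimes\theta$ for every non-trivial character $\theta:H\to\C^*$.
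\end{defi}

The goal of this section is the following theorem.

\begin{thm}\label{thm:forms}
If $(U,H,H^+,d)$ is admissible, then $Q$ is isomorphic to a connected component of some $M_{n,\mathrm v}$, and $\cM_{n,\mathrm v}$ is smooth over it.
\end{thm}

\subsection{Construction of $X_F$}

\begin{const}\label{const:XF}
Fix a prime $p>|H^+|$. Let $P=\mathbb F_p[H^+]$ be the regular module, and put
\[
\tH=P\rtimes H\ \lhd\ P\rtimes H^+.
\]
The group $\tH$ acts on $U$ through $H$. Choose a representation $E$ of $\tH$, of dimension $k>N$, such that
\begin{enumerate}
\item[(a)] every irreducible representation of $\tH$ has multiplicity at least $4$ in $E$;
\item[(b)] two irreducible representations have the same multiplicity in $E$ if and only if they are conjugate under $H^+$.
\end{enumerate}
Let $E'$ be a second copy of $E$. Fix a positive integer $m$ with $k/m<\min\{c_1(N,d),1/d\}$. For $0\ne F\in W$ define
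\[
R_F=\Sym(U\oplus E\oplus E')[u,v]/(uv-F),\qquad C_F=\Spec R_F .
\]
We denote the coordinates in $U,E,E'$ by $z,w,w'$, and we grade $R_F$ by $\Z^3$ as follows:
\begin{gather*}
\deg z=(1,0,0),\qquad \deg w=(0,1,0),\qquad \deg w'=(0,0,1),\\
\deg u=(d/2,-m,m),\qquad \deg v=(d/2,m,-m).
\end{gather*}
This gives an action of $\bS=\Gm^3$. It commutes with the action of $\tH$ that fixes $u$ and $v$. Put $\kappa=(N,k,k)$ and
\[
X'_F=\Proj\bigoplus_{j\ge0}(R_F)_{j\kappa},\qquad X_F=X'_F/\tH .
\]
\end{const}

With the convention that negative symmetric powers vanish, we have
\begin{equation}\label{eq:pieces}
(R_F)_{(i,j,j')}=\bigoplus_{a\in\Z}u^{a_+}v^{a_-}\,\Sym^{i-d|a|/2}U\otimes\Sym^{j+ma}E\otimes\Sym^{j'-ma}E'.
\end{equation}
In particular $(R_F)_{(d,0,0)}=\Sym^dU$, and the graded pieces in the degrees of the generators are exactly $U$, $E$, $E'$, $\C u$ and $\C v$.

Let $C_F^\circ\subseteq C_F$ be the open set where the vectors $z,w,w'$ are non-zero and $w$ is not an eigenvector of any non-trivial element of $\tH$.

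\begin{lem}\label{lem:basic}
\begin{enumerate}
\item $C_F$ is normal with canonical singularities, and $C_F\setminus C_F^\circ$ has codimension at least $4$.
\item $C_F^\circ$ is an $(\bS\times\tH)$-torsor over an open set $X_F^\circ\subseteq X_F$ whose complement has codimension at least $4$.
\item $X'_F$ and $X_F$ are Fano varieties, $X_F'\to X_F$ is \'etale in codimension one, and $H^0(X'_F,-jK_{X'_F})=(R_F)_{j\kappa}$.
\item The $X_F$ form a flat family over $W\setminus\{0\}$ satisfying Koll\'ar's condition.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Given a point of $C_F$, fix its coordinates $w,w'$, and restrict $z$ to an affine line through the given value on which $F\not\equiv0$. This cuts out, by a regular sequence, a surface $uv=f(x)$ with at worst Du Val singularities. So $C_F$ has rational singularities by \cite{Elk78}. They are Gorenstein, hence canonical.

The locus $z=0$ has codimension $N$ in $C_F$. By (a), every eigenspace of a non-trivial element of $\tH$ has codimension at least $4$. The equation does not involve $w$ or $w'$, so the codimension bound follows.

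(2) In degree $j\kappa$ with $j>0$, only the terms with $|a|\le jk/m$ occur in \eqref{eq:pieces}, and they have positive degree in $z$. So at a point where some element of such a degree does not vanish, one of the triples $(z,w,w')$, $(z,w,u)$, $(z,w',v)$ has three non-zero members. The stabilizer in $\bS$ is then finite. Hence $X'_F$ is the geometric quotient of the set of these points, and all orbits in this set have dimension $3$. This set contains $C_F^\circ$.

If $(s,g)\in\bS\times\tH$ fixes a point of $C_F^\circ$, then $w$ is an eigenvector of $g$. Thus $g=1$, and then $s=1$. This proves (2).

(3) By the slice theorem, $X'_F$ and $X_F$ are \'etale locally quotients of canonical singularities by finite groups acting freely in codimension one. So they are klt. The residue form generating $\omega_{C_F}$ has degree $(N+d,k,k)-(d,0,0)=\kappa$. By (2) and normality, the sections of $-jK_{X'_F}$ are the elements of degree $j\kappa$, and $-K_{X'_F}$ is ample. The statements about $X_F$ follow from (2).

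(4) Perform the construction over $W\setminus\{0\}$, starting from the flat family of the $C_F$. The structure sheaf of the quotient and all reflexive powers of its relative canonical sheaf are sheaves of semi-invariants for the reductive group $\bS\times\tH$. Hence they are flat and commute with base change.
\end{proof}

\subsection{K-stability of $X_F$}
The next proposition is a variant of the reduction in \cite[Theorem 1.6]{Wan24}. We reduce by a non-abelian group, so we give a direct proof.

\begin{prop}\label{prop:K}
If $F\in W$ is semistable (resp.\ polystable) for $Z_1$, then $X_F$ is K-semistable (resp.\ K-polystable).
\end{prop}

\begin{proof}
Apply Theorem \ref{thm:Luna} to the group $\{g\in\GL(U):(\det g)^{|H|}=1\}$. It shows that a $Z_1$-polystable form in $W$ is $\SL(U)$-polystable. A $Z_1$-semistable form has a $Z_1$-polystable form in its orbit closure, so it is $\SL(U)$-semistable.

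Let $Y=\Proj\Sym U\cong\PP^{N-1}$, let $D\subseteq Y$ be the divisor of $F$, and write $X'=X'_F$. By Theorems \ref{thm:finite} and \ref{thm:ADL}, it is enough to find a rational number $0<c\le k/m$ such that $X'$ is K-semistable (resp.\ K-polystable) whenever $(Y,cD)$ is.

\smallskip\noindent\emph{Step 1: invariant valuations.}
The group $\mathbb G=\Gm\times\SL(E)\times\SL(E')$ acts on $X'$, where $\Gm$ has weight $1$ on $u$ and $-1$ on $v$. Choose a non-zero $z_0\in U$, and put
\[
s_0=z_0^Nw_0^k(w_0')^k,\qquad t=\frac{u\,w_0^m}{z_0^{d/2}(w_0')^m},\qquad f=\frac F{z_0^d}.
\]
Let $y$ denote the $2k-2$ functions $w_i/w_0$ and $w_i'/w_0'$. Then $\C(X')=\C(Y)(t,y)$. After division by $s_0^j$, the $a$-th summand of $(R_F)_{j\kappa}$ in \eqref{eq:pieces} is spanned by functions
\begin{equation}\label{eq:basis}
t^af^{a_-}\,\frac g{z_0^e}\,y^b,\qquad g\in\Sym^eU,\quad e=jN-d|a|/2 .
\end{equation}

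Let $\nu$ be a $\mathbb G$-invariant divisorial valuation on $X'$. Its restriction $\bar\nu$ to $\C(Y)$ is divisorial or trivial \cite[Lemma 4.1]{BHJ17}. Choose $z_0$ not vanishing on the center of $\bar\nu$, and let $\xi=\nu(t)\in\Q$.

As a $\mathbb G$-module, $(R_F)_{j\kappa}$ is a sum of pairwise non-isomorphic irreducible modules indexed by $a$, with multiplicity spaces $\Sym^eU$. The filtration defined by $\nu$ consists of $\mathbb G$-submodules, so it comes from filtrations of these multiplicity spaces. It follows that
\begin{equation}\label{eq:gauss}
\nu\Big(\sum g_{a,b}\,t^ay^b\Big)=\min_{a,b}\{\bar\nu(g_{a,b})+a\xi\},\qquad g_{a,b}\in\C(Y).
\end{equation}
Indeed, both sides define valuations, and they agree on $(R_F)_{j\kappa}/s_0^j$ for all sufficiently divisible $j$.

\smallskip\noindent\emph{Step 2: the invariant $\beta$.}
Up to a constant, the rational canonical form $s_0^{-1}$ equals $\omega_Y\wedge\frac{dt}t\wedge dy$, where $\omega_Y$ is the standard volume form on $\{z_0\ne0\}$. Take a smooth model $\widetilde Y$ of $Y$ on which $\bar\nu$, if non-trivial, is given by a prime divisor. By \eqref{eq:gauss}, $\nu$ is a monomial valuation on $\widetilde Y\times\PP^1\times\mathbb A^{2k-2}$ with respect to this divisor and to $t=0$ or $t=\infty$. The form has simple poles along $t=0$ and $t=\infty$. Therefore
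\[
A_{X'}(\nu)-\nu(s_0)=A_Y(\bar\nu).
\]

By \eqref{eq:gauss}, the functions \eqref{eq:basis} give a basis compatible with $\nu$ when $g$ runs over bases compatible with $\bar\nu$. As $j\to\infty$, the degrees $e$ tend to infinity uniformly. The distribution of $a/j$ converges to the probability measure $\rho$ on $[-k/m,k/m]$ with density proportional to
\[
(N-d|x|/2)^{N-1}(k+mx)^{k-1}(k-mx)^{k-1}.
\]
Hence
\[
S(-K_{X'};\nu)-\nu(s_0)=\int\Big(x\xi+x_-\,\bar\nu(D)+\big(N-d|x|/2\big)S(\cO_Y(1);\bar\nu)\Big)\,d\rho(x).
\]
Put $c=\int x_-\,d\rho$. This is a rational number in $(0,k/m]$. The measure $\rho$ is even, so $\int x\,d\rho=0$ and $\int|x|\,d\rho=2c$. We conclude that
\begin{equation}\label{eq:beta}
\beta_{X'}(\nu)=A_Y(\bar\nu)-c\,\bar\nu(D)-(N-cd)\,S(\cO_Y(1);\bar\nu)=\beta_{Y,cD}(\bar\nu).
\end{equation}
By Theorem \ref{thm:val}, this proves the semistable case.

\smallskip\noindent\emph{Step 3: polystability.}
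Suppose that $(Y,cD)$ is K-polystable and $\beta_{X'}(\nu)=0$. By \eqref{eq:beta} and Theorem \ref{thm:val}, $\bar\nu$ is trivial or a weight valuation of $(Y,cD)$. So $\bar\nu$ is given by rational weights $r_i\ge0$ on a basis $z_i$ of $U$, with $r_0=0$, for which $F$ is homogeneous of weight $\bar\nu(D)$.

Use this $z_0$ to define $t$ and $\xi$. Give $u$ the weight $\xi$, give $v$ the weight $\bar\nu(D)-\xi$, and give $w,w'$ the weight $0$. This is a rational grading of $R_F$. By \eqref{eq:basis} and \eqref{eq:gauss}, its weight valuation is $\nu$. So $X'$ is K-polystable by Theorem \ref{thm:val}.
\end{proof}

\subsection{Deformations of $X_F$}
The following depth argument goes back to Schlessinger \cite{Sch71}.

\begin{lem}\label{lem:def}
Every flat first order deformation of $X_F$ is isomorphic to $X_{F+\epsilon F_1}$ for some $F_1\in W$.
\end{lem}

\begin{proof}
Write $X^\circ=X_F^\circ$ and $C^\circ=C_F^\circ$, and let $\pi:C^\circ\to X^\circ$ be the torsor. Since $X_F$ is normal and $X_F\setminus X^\circ$ has codimension at least two, the structure sheaf of a first order deformation is the push-forward of its restriction to $X^\circ$. So it suffices to show that the Kodaira--Spencer map $W\to\Ext^1(\Omega_{X^\circ},\cO)$ is surjective.

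The variety $C_F$ is Cohen--Macaulay. By Lemma \ref{lem:basic}(1),
\[
H^0(C^\circ,\cO)=R_F,\qquad H^1(C^\circ,\cO)=H^2(C^\circ,\cO)=0.
\]
On $C^\circ$ we have the conormal sequence and the cotangent sequence of $\pi$:
\[
0\to\cO\to\cO^{N+2k+2}\to\Omega_{C^\circ}\to0,\qquad
0\to\pi^*\Omega_{X^\circ}\to\Omega_{C^\circ}\to\cO^3\to0 .
\]
By the vanishing above, they give surjections
\[
R_F\twoheadrightarrow\Ext^1(\Omega_{C^\circ},\cO)\twoheadrightarrow\Ext^1(\pi^*\Omega_{X^\circ},\cO).
\]
These are $(\bS\times\tH)$-equivariant once the grading of $R_F$ is shifted by the degree $(d,0,0)$ of the equation. Taking invariants gives a surjection from $(R_F)_{(d,0,0)}^{\tH}=W$ onto $\Ext^1(\Omega_{X^\circ},\cO)$. Up to sign, the first map sends $F_1$ to the deformation $uv=F+\epsilon F_1$, and the second sends an equivariant deformation to its quotient.
\end{proof}

\subsection{Isomorphisms}
We now use the group $P$ and condition (b).

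\begin{lem}\label{lem:group}
Let $\tau$ be an automorphism of $\tH$ such that $\tau^*E\cong E\otimes\theta$ for a character $\theta:\tH\to\C^*$. Then $\tau(P)=P$, and $\tau$ acts on $H=\tH/P$ as conjugation by an element of $H^+$.
\end{lem}

\begin{proof}
Comparing the multiplicities of the trivial representation and using (b), we get $\theta=1$. By (b) again, $\tau$ preserves each $H^+$-orbit of irreducible characters of $\tH$. The sums over these orbits span the $H^+$-invariant class functions on $\tH$. So $\tau(x)$ is conjugate to $x$ in $P\rtimes H^+$ for every $x\in\tH$.

In particular $\tau(P)=P$, and $P$ is the union of the subspaces $\ker(\tau-h)$ for $h\in H^+$. A proper subspace has at most $|P|/p$ elements, and $p>|H^+|$. Hence $\tau|_P=h$ for some $h\in H^+$.

Apply $\tau$ to $gxg^{-1}$, where $g\in\tH$ and $x\in P$. This shows that $\tau(g)$ acts on $P$ as $hgh^{-1}$. Since $H^+$ acts faithfully on $P$, the lemma follows.
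\end{proof}

\begin{lem}\label{lem:iso}
For non-zero $F,F'\in W$, we have $X_F\cong X_{F'}$ if and only if $F'\in H^+Z\cdot F$.
\end{lem}

\begin{proof}
An element $\gamma\in Z$, extended by the identity on the other variables, gives an equivariant isomorphism $R_F\cong R_{\gamma F}$. For $h\in H^+$, condition (b) gives isomorphisms of $E$ and $E'$ with their conjugates by $h$. Together with $h\in\GL(U)$ they define a graded isomorphism $R_F\cong R_{hF}$ that normalizes the action of $\tH$. This proves the ``if'' part.

Conversely, let $\psi:X_F\to X_{F'}$ be an isomorphism. Let $O\subseteq C_F^\circ$ and $O'\subseteq C_{F'}^\circ$ be the preimages of $X_F^\circ\cap\psi^{-1}(X_{F'}^\circ)$ and of its image under $\psi$. By Lemma \ref{lem:basic}, their complements in $C_F$ and $C_{F'}$ have codimension at least $4$.

The ring $R_F$ is normal, and it is positively graded by the sum of the three degrees. So $C_F$ is contractible, has trivial Picard group, and has only constant units. Complete intersection local rings are pure in dimension at least $3$ and parafactorial in dimension at least $4$ \cite[X.3.4, XI.3.13]{SGA2}. Hence
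\[
\pi_1^{\text{\'et}}(O)=1,\qquad\Pic(O)=0,\qquad H^0(O,\cO)=R_F,
\]
and similarly for $O'$.

It follows that $O/\bS$ and $O'/\bS$ are universal \'etale covers with deck group $\tH$. So $\psi$ lifts to an isomorphism $O/\bS\to O'/\bS$, equivariant with respect to some $\tau\in\Aut(\tH)$. Moreover, the torsor $O\to O/\bS$ identifies the character group of $\bS$ with $\Pic(O/\bS)$, and likewise for $O'$. So there is a further lift $\Psi:O\to O'$, equivariant with respect to an automorphism of $\bS$. For $g\in\tH$, the maps $\Psi\circ g$ and $\tau(g)\circ\Psi$ differ by a morphism $O\to\bS$, which is constant.

We obtain an isomorphism $\Phi:R_F\to R_{F'}$ that maps graded pieces to graded pieces. On each piece it intertwines $g$ and $\tau(g)$ up to a character of $\tH$. The relation $uv-F$ has no linear term, so $\Phi$ permutes the five spaces of minimal generators $U,E,E',\C u,\C v$. Their dimensions are $N,k,k,1,1$, with $1<N<k$. Thus
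\[
\Phi(U)=U,\qquad \Phi(E)\in\{E,E'\},\qquad \Phi(uv)\in\C^*uv.
\]
Put $\gamma=\Phi|_U$. Then $\gamma F\in\C^*F'$. Lemma \ref{lem:group} applies to $\tau$, so there are $h\in H^+$ and a character $\theta$ of $H$ with
\[
\gamma g\gamma^{-1}=\theta(g)\,hgh^{-1}\quad\text{in }\GL(U),\qquad g\in H .
\]
Then $U\cong U\otimes\theta$, so $\theta=1$ by admissibility. Hence $h^{-1}\gamma\in Z$. As $Z$ contains the scalars, $F'\in H^+Z\cdot F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:forms}]
Lemma \ref{lem:basic} and Proposition \ref{prop:K} give a morphism $\phi:W^{ss}\to\cM=\cM_{n,\mathrm v}$, with $n=N+2k-2$. Write $M=M_{n,\mathrm v}$.

Let $B$ be the complete local ring of a miniversal deformation of $\phi(F)$ in $\cM$. By Lemma \ref{lem:def}, the induced map $B\to\widehat\cO_{W,F}$ is injective on cotangent spaces. The target is a power series ring, so $B$ is a power series ring on part of a coordinate system of the target. Thus $\phi$ is smooth, and its image is a smooth open substack $\cU\subseteq\cM$.

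By Lemma \ref{lem:iso}, $\varpi\circ\phi$ is constant on $H^+Z$-orbits. So it descends to a morphism $\bar\phi:Q\to M$ with image $\varpi(\cU)$. Every closed point of $Q$ is represented by a polystable $F$, and then $X_F$ is K-polystable by Proposition \ref{prop:K}. Hence $\bar\phi$ is injective by Lemma \ref{lem:iso}.

For the same reason, $\cU$ contains the closed point of the fiber of $\varpi$ over each closed point of $\varpi(\cU)$. Being open, it contains the whole fiber. So $\cU=\varpi^{-1}(\varpi(\cU))$, and $\varpi(\cU)$ is open in $M$. As an open subscheme it is the good moduli space of $\cU$, hence normal. It is also closed and connected, because $Q$ is projective and irreducible.

Thus $\bar\phi$ is a proper bijective morphism from the variety $Q$ onto a normal connected component of $M$. By Zariski's main theorem, it is an isomorphism onto this component.
\end{proof}

\section{Realization of GIT quotients}\label{sec:real}

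In this section we show that the quotients in Theorem \ref{thm:intro} come from admissible data. There are two difficulties. The group $H$ must have no unwanted invariants of degree $d$. Also, its centralizer always contains a torus rescaling the summands of $U$, and neither this torus nor any of its finite subgroups may change the quotient. We deal with them in turn.

\subsection{Selecting invariants}

\begin{defi}
A \emph{block system} consists of a finite group $H_0\rtimes\Gamma$ and finitely many representations $U_\beta=A_\beta\otimes B_\beta$, $\beta\in\cB$, called \emph{blocks}. Here $A_\beta\neq0$ is a vector space with trivial action, and $B_\beta$ is a representation of $H_0\rtimes\Gamma$ that is irreducible under $H_0$. Different blocks may be isomorphic. We put
\[
\delta=(\dim U_\beta)_\beta\in\Z^\cB,\qquad G_1=\Gamma\times\prod_\beta\SL(A_\beta).
\]
For $\mu\in\Z_{\ge0}^\cB$ we define the $G_1$-module
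\[
I_\mu=\Big(\bigotimes_\beta\Sym^{\mu_\beta}U_\beta\Big)^{H_0}.
\]
\end{defi}

\begin{prop}\label{prop:select}
Fix a block system, a lattice $\Lambda_0$ and a homomorphism $\mu:\Lambda_0\to\Z^\cB$. Let $\lambda_1,\dots,\lambda_l\in\Lambda_0$ be primitive vectors with $\mu(\lambda_a)\in\Z^\cB_{\ge0}\setminus\{0\}$, and let $\chi\in\Lambda_0\otimes\Q$ satisfy $\mu(\chi)=\delta$. Put $W_0=\bigoplus_aI_{\mu(\lambda_a)}$, and grade $\C[W_0]$ by giving degree $\lambda_a$ to the linear functions on the $a$-th summand. If
\[
\Proj\bigoplus_{k\ge0}\C[W_0]^{G_1}_{k\chi}
\]
is non-empty, then it is isomorphic to the variety $Q$ of an admissible $(U,H,H^+,d)$.
\end{prop}

\begin{proof}
\emph{Step 1: a Cayley polytope.}
Put $h=|\delta|$ and $h_0=(l-\frac12)h$. Add a block $U_\infty=\C^{4h_0}$, and multiply $H_0$ by the monomial group $\bmu_4^{4h_0}\rtimes\mathfrak S_{4h_0}$, acting on this block only. The group $\Gamma$ acts trivially on $U_\infty$. The invariants of degree $4$ in this block form a line.

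Let $\Lambda=\Lambda_0\oplus\Z e_0\oplus\dots\oplus\Z e_l$, and let $\hgt:\Lambda\to\Z$ be the sum of the coordinates along the $e_a$. Extend $\mu$ by letting $\mu(e_0)$ be $4$ times the basis vector of the new block, and $\mu(e_a)=0$ for $a\ge1$. Put
\[
\hat\chi=\chi+h_0e_0+h(e_1+\dots+e_l),\qquad \cA=\{e_0\}\cup\{e_a,\ e_a+\lambda_a: 1\le a\le l\}.
\]
Then $\mu(\hat\chi)$ is the dimension vector of the enlarged system, and
\begin{equation}\label{eq:two}
|\mu(\hat\chi)|=h+4h_0=2\hgt(\hat\chi).
\end{equation}

The equation $\sum\alpha_a\lambda_a=\chi$ has a non-negative solution, by the non-emptiness assumption. Applying $|\mu(\cdot)|$ shows that every such solution has $\alpha_a\le h$. Hence $\hat\chi$ lies in the cone spanned by $\cA$.

A lattice point in the convex hull of $\cA$ is either $e_0$ or lies on a segment $[e_a,e_a+\lambda_a]$. The $\lambda_a$ are primitive, so it belongs to $\cA$. We can therefore choose a full-dimensional rational polytope $\square$ in the hyperplane $\{\hgt=1\}$ that contains $\cA$ in its interior and contains no other point of $\Lambda$.

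Write the cone over $\square$ as $\{\hgt+\ell'_\rho\ge0,\ 1\le\rho\le r\}$, where the $\ell'_\rho$ are rational linear forms vanishing at $\hat\chi$. We may assume $\sum\ell'_\rho=0$. Indeed, for $M\gg0$, adding $M$ copies of $-\frac1M\sum\ell'_\rho$ to the list does not change the cone. For a large and sufficiently divisible even integer $q$, put
\[
\ell_\rho=q(\hgt+\ell'_\rho)\quad(1\le\rho\le r),\qquad\ell_0=(q+2)\hgt-|\mu(\cdot)|.
\]
The forms $\ell_1,\dots,\ell_r$ take even values on $\Lambda$, and they span the dual of $\Lambda\otimes\Q$. All of $\ell_0,\dots,\ell_r$ are non-negative on $\cA$. Set $s=q\hgt(\hat\chi)$ and $d=(r+1)q+2$. Using \eqref{eq:two}, we get
\begin{equation}\label{eq:balance}
\ell_\rho(\hat\chi)=s\quad(0\le\rho\le r),\qquad|\mu(\cdot)|+\sum_{\rho=0}^r\ell_\rho=d\cdot\hgt .
\end{equation}

\smallskip\noindent\emph{Step 2: the group $H$.}
Let $U$ be the direct sum of all the blocks and of lines $\C z_{\rho,i}$, for $0\le\rho\le r$ and $i\in\Z/s$. The ring $\Sym U$ is graded by the lattice $\mathsf M$ that has one basis vector for each block and each line. Let $\mathsf M'\subseteq\mathsf M$ be the image of
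\[
\Lambda^{s}\to\mathsf M,\qquad(x_i)_{i\in\Z/s}\mapsto\Big(\sum_i\mu(x_i),\ \big(\ell_\rho(x_i)\big)_{\rho,i}\Big).
\]
It has the following two properties.
\begin{enumerate}
\item[(i)] Its elements with non-negative entries of sum $d$ are exactly the images of the tuples that have one entry in $\cA$ and all other entries zero.
\item[(ii)] It contains no difference of two distinct basis vectors of $\mathsf M$.
\end{enumerate}
For (i), non-negativity puts each $x_i$ in the cone over $\square$, and $\sum\hgt(x_i)=1$ by \eqref{eq:balance}. So one $x_i$ lies in $\square\cap\Lambda=\cA$ and the others vanish. For (ii), the entries $\ell_\rho(x_i)$ with $\rho\ge1$ are even, so in such a difference they vanish. This forces all $x_i=0$.

Properties (i) and (ii) exclude only finitely many vectors of $\mathsf M$. So they also hold for $\mathsf M''=\mathsf M'+q'\mathsf M$ if $q'$ is sufficiently divisible. The finite abelian group $\mathsf A=\Hom(\mathsf M/\mathsf M'',\C^*)$ acts on $U$ through the grading. It commutes with $H_0\rtimes\Gamma$, which we let fix the $z_{\rho,i}$. It is normalized by the group $\Z/s$ that shifts the index $i$ and fixes the blocks. Let $H\subseteq\GL(U)$ be generated by $H_0$, $\mathsf A$ and $\Z/s$, and let $H^+$ be generated by $H$ and $\Gamma$. Then $H\lhd H^+$ are finite groups. By (i),
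\begin{equation}\label{eq:W}
W=(\Sym^dU)^H=\bigoplus_{x\in\cA}I_{\mu(x)}\cdot\sum_{i\in\Z/s}\prod_{\rho=0}^rz_{\rho,i}^{\ell_\rho(x)}\ \cong\ W_0\oplus\C^{l+1},
\end{equation}
and $G_1$ acts trivially on $\C^{l+1}$.

\smallskip\noindent\emph{Step 3: the quotient.}
By (ii), $\mathsf A$ acts on the blocks and on the lines by pairwise distinct characters. By Schur's lemma, the centralizer of $H$ is therefore $Z=\mathbb T\cdot\prod\SL(A_\beta)$. Here $\mathbb T$ is the torus that rescales each block and each of the $r+1$ spaces $\bigoplus_i\C z_{\rho,i}$.

The torus $\mathbb T$ acts on the summand of \eqref{eq:W} indexed by $x$ with weight $(\mu(x),\ell_0(x),\dots,\ell_r(x))$. This linear function of $x\in\Lambda\otimes\Q$ is injective. By \eqref{eq:balance}, its value at $\hat\chi$ is the determinant character of $U$. The $Z_1$-invariants are the sums of semi-invariants for powers of the determinant. So, grading $\C[W]$ by $\Lambda$, we get
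\[
\C[W]^{H^+Z_1}=\bigoplus_{k\ge0}\C[W]^{G_1}_{k\hat\chi},
\]
and $k$ is proportional to the polynomial degree.

Let $k$ be even. Consider a function on $W_0$ of multidegree $(\alpha_a)$ with $\sum\alpha_a\lambda_a=k\chi$. Exactly one monomial on $\C^{l+1}$ completes it to degree $k\hat\chi$, namely the one with exponents $kh_0$ and $kh-\alpha_a\ge0$. Hence setting the coordinates on $\C^{l+1}$ equal to $1$ gives isomorphisms
\[
\C[W]^{G_1}_{k\hat\chi}\cong\C[W_0]^{G_1}_{k\chi},
\]
compatible with products. So $Q$ is the required variety.

\smallskip\noindent\emph{Step 4: admissibility.}
Clearly $\dim U\ge4$ and $d$ is even. Suppose $U\cong U\otimes\theta$. Then $\theta(g)=1$ whenever $g$ has non-zero trace on $U$. The elements of $\Z/s$ have positive trace. The elements of $H_0$ fix all the $z_{\rho,i}$, and by \eqref{eq:two} these span more than half of $U$. So their traces are non-zero too.

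Thus the isomorphism $U\cong U\otimes\theta$ commutes with $H_0$, and it preserves the $H_0$-isotypic component $U_\infty$. Since $\mathsf A$ acts on $U_\infty$ by scalars, $\theta$ is also trivial on $\mathsf A$. Hence $\theta=1$.
\end{proof}

\subsection{Construction of the block system}
Let $O_b=\{\pm1\}^b\rtimes\mathfrak S_b$ be the group of signed permutations, acting on $B=\C^b$. For a partition $\pi$ of $a\le b$, let $\sigma_\pi$ be the Specht module and $\mathbf S_\pi$ the Schur functor. Let $\eta:O_a\to\{\pm1\}$ be the product of the signs, and put
\[
L(\pi)=\Ind_{O_a\times O_{b-a}}^{O_b}\big((\sigma_\pi\otimes\eta)\boxtimes1\big).
\]
By Clifford theory this representation is irreducible. Its dimension is $\binom ba\dim\sigma_\pi$.

\begin{lem}\label{lem:reps}
\begin{enumerate}
\item For every vector space $A$, we have $(\Sym^a(A\otimes B)\otimes L(\pi))^{O_b}\cong\mathbf S_\pi A$.
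\item There is a subgroup $K\subseteq O_b$ with $\dim L(\pi)^K=1$.
\item Let $M$ be an irreducible representation of a finite group $\Gamma$. Extend it to $\Gamma'=\Gamma\times\bmu_{|\Gamma|}$ by letting the second factor act by scalar multiplication. Then the numbers $\dim M^K$, for subgroups $K\subseteq\Gamma'$, have greatest common divisor $1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By Frobenius reciprocity, the left side is the space of $(O_a\times O_{b-a})$-invariants in $\Sym^a(A\otimes B)\otimes\sigma_\pi\otimes\eta$. Invariance under the signs forces odd degree in each of the first $a$ copies of $A$. The total degree is $a$, so we are left with $(A^{\otimes a}\otimes\sigma_\pi)^{\mathfrak S_a}=\mathbf S_\pi A$.

(2) The characters of $\{\pm1\}^b$ in $L(\pi)$ are the products of $a$ distinct signs. So the kernel of the product of the first $a$ signs has fixed space $\sigma_\pi$. Let $K$ be generated by this kernel and the Young subgroup $\mathfrak S_\pi\subseteq\mathfrak S_a$. By Young's rule, $\dim\sigma_\pi^{\mathfrak S_\pi}=1$.

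(3) By Brauer's induction theorem, the character of $M$ is an integral combination of characters $\Ind_J^\Gamma\theta$, with $J\subseteq\Gamma$ a subgroup and $\theta$ one-dimensional. So $1=\langle M,M\rangle$ is an integral combination of the numbers $\langle\theta,M|_J\rangle$. Each of these equals $\dim M^K$ for $K=\{(g,\theta(g)^{-1}):g\in J\}$.
\end{proof}

\begin{const}\label{const:blocks}
Write $G=T\times G'$, where $G'=\Gamma\times\prod_{j\in J_0}\SL(A_j)$ and $n_j=\dim A_j\ge2$. Decompose $V=V_1\oplus\dots\oplus V_l$ into irreducible representations. Let $m_i$ be the character of $T$ on $V_i$. As a $G'$-module,
\[
V_i=M_i\otimes\bigotimes_{j\in J_0}\mathbf S_{\pi_{ij}}A_j,
\]
where $M_i$ is an irreducible representation of $\Gamma$. We extend $M_i$ to $\Gamma'=\Gamma\times\bmu_{|\Gamma|}$ as in Lemma \ref{lem:reps}(3). By that lemma, there are finitely many subgroups $K_j\subseteq\Gamma'$, indexed by $j\in J_i$, such that the numbers $n_j=\dim M_i^{K_j}$ are positive and have greatest common divisor $1$. For these $j$ put $A_j=\C^{n_j}$. Let $J=J_0\sqcup J_1\sqcup\dots\sqcup J_l$.

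Let $\mathcal P$ be the following list of $J$-tuples of partitions. Repeated tuples count as different members, and unspecified entries are empty.
\begin{itemize}
\item For $1\le i\le l$, the tuple $\pi_i=(\pi_{ij})_{j\in J_0}$.
\item For $j\in J$, the tuple $\varepsilon_j$ with entry $(1^{n_j})$ at $j$.
\item For $j\in J\setminus J_0$, the tuple $\iota_j$ with entry $(1)$ at $j$.
\end{itemize}
Fix $b\gg0$ and let $O=\Gamma'\times\Z/5\times O_b^J$. Let $B_j$ be the standard representation of the $j$-th factor $O_b$. For $\pi\in\mathcal P$, let $L_\pi$ be the representation of $O_b^J$ obtained by applying $L(\cdot)$ to each entry and taking the outer tensor product. By Lemma \ref{lem:reps}(2) we can choose $K_\pi\subseteq O_b^J$ with $\dim L_\pi^{K_\pi}=1$. Consider the transitive $O$-sets
\[
\Omega_*=\Gamma',\qquad\Omega_j=\Gamma'/K_j\times\Z/5\ \ (j\in J\setminus J_0),\qquad\Omega_\pi=O_b^J/K_\pi\times\Z/5\ \ (\pi\in\mathcal P).
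\]
Let $H_0=\big(\prod_\Omega\bmu_4^\Omega\big)\rtimes O$, where $\Omega$ runs over these sets. The blocks are
\[
A_j\otimes B_j\ \ (j\in J),\qquad M_i\ \ (1\le i\le l),\qquad L_\pi\ \ (\pi\in\mathcal P),\qquad\C^\Omega\ \ (\text{all }\Omega).
\]
The group $\bmu_4^\Omega$ acts diagonally on $\C^\Omega$ and trivially on the other blocks. Finally, a separate copy of $\Gamma$ acts on $\Omega_*$ by $g\mapsto g\gamma^{-1}$, hence on $\C^{\Omega_*}$ and on $\bmu_4^{\Omega_*}$. It acts trivially on the other blocks and on the other factors of $H_0$. This defines a block system with $G_1=\Gamma\times\prod_{j\in J}\SL(A_j)$.
\end{const}

We write $x_j$, $[M_i]$, $[L_\pi]$ and $[\Omega]$ for the basis vectors of $\Z^\cB$ that correspond to the four kinds of blocks.

\begin{lem}\label{lem:pieces}
The following table gives the $G_1$-modules $I_\mu$. In row {\rm(4)}, $j\in J_i$ with $i\ge1$, and $\C^{n_j}$ has the trivial action.
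\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|l|c}
 &\mu&I_\mu\\\hline
(0)&\mu_i:=\sum_{j\in J_0}|\pi_{ij}|\,x_j+[L_{\pi_i}]+[M_i]+4[\Omega_*]&V_i\\
(1)&4[\Omega]&\C\\
(2)&{[L_\pi]}+4[\Omega_\pi]&\C\\
(3)&n_jx_j+[L_{\varepsilon_j}]&\C\\
(4)&x_j+[L_{\iota_j}]+[M_i]+4[\Omega_j]&A_j\otimes\C^{n_j}
\end{array}
\]
Moreover, $\delta$ is a linear combination of all the vectors in rows {\rm(1)--(4)} with positive rational coefficients.
\end{lem}

\begin{proof}
The $\bmu_4^\Omega$-invariants in $\Sym^4\C^\Omega$ are spanned by the fourth powers of the basis vectors, so they form the permutation module $\C[\Omega]$. If $\Omega=O/K$, then $(L\otimes\C[\Omega])^O\cong L^K$ for every $O$-module $L$. For $\Omega_*$, the map $m\mapsto\sum_{g\in\Gamma'} gm\otimes g$ is an isomorphism $M_i\cong(M_i\otimes\C[\Gamma'])^{\Gamma'}$. It is equivariant for the copy of $\Gamma$ acting by right translation. Together with Lemma \ref{lem:reps}(1), this gives the table.

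For the last claim we choose the coefficients from the bottom row upwards.
\begin{itemize}
\item In row (4), take $c_j=\dim M_i/|J_i|$. Put $c_j=0$ for $j\in J_0$.
\item In row (3), take $b-c_j/n_j$.
\item In row (2), take $\dim L_{\pi_i}$ for $\pi_i$, take $b-c_j$ for $\iota_j$, and take $\binom b{n_j}-b+c_j/n_j$ for $\varepsilon_j$.
\end{itemize}
These coefficients are positive for $b\gg0$, since for each $j$ either $n_j\ge2$ or $c_j>0$. The resulting sum agrees with $\delta$ except in the coordinates $[\Omega]$.

The coordinate of this sum along $[\Omega_*]$ is $0$. Its coordinate along $[\Omega_\pi]$ is at most $4\dim L_\pi$, and along $[\Omega_j]$ it is at most $4\dim M_i$. An irreducible representation with a non-zero $K$-fixed vector has dimension at most the index of $K$. So these coordinates are at most $\frac45|\Omega|$, and the coefficients required in row (1) are positive.
\end{proof}

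\subsection{Proof of the main theorem}

\begin{thm}\label{thm:main}
Let $G$ and $V$ be as in Theorem \ref{thm:intro}. Then $\PP(V)\git G$ is isomorphic to a connected component of some $M_{n,\mathrm v}$, and $\cM_{n,\mathrm v}$ is smooth over it.
\end{thm}

\begin{proof}
By Theorem \ref{thm:forms}, it is enough to obtain $\Proj\C[V]^G$ from Proposition \ref{prop:select}. We use the block system of Construction \ref{const:blocks}, and we let $W_0$ be the direct sum of all the modules in Lemma \ref{lem:pieces}.

For $j\notin J_0$, the group $\SL(A_j)$ acts only on the summand $A_j\otimes\C^{n_j}$. Its invariants there are generated by the determinant. Hence
\begin{equation}\label{eq:poly}
\C[W_0]^{G_1}=\C[V]^{G'}[f_1,\dots,f_t],
\end{equation}
with one free variable $f_a$ for each summand in rows (1)--(4). In rows (1)--(3) it is a coordinate, and in row (4) it is a determinant of degree $n_j$. Let $\nu_a\in\Z^\cB$ be $\deg f_a$ times the corresponding vector in the table. Let $\mathsf N\subseteq\Z^\cB$ be the subgroup generated by the $\nu_a$.

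Rows (1), (2) and (3) show in turn that $\mathsf N$ contains all $4[\Omega]$, all $[L_\pi]$ and all $n_jx_j$. By row (4), it then contains $n_j[M_i]$ for every $j\in J_i$, and hence $[M_i]$. In particular $\mathsf N$ has finite index in $\Z^\cB$. So
\[
\mathsf L=\Big\{\alpha\in\Z^l:\sum_i\alpha_i\mu_i\in\mathsf N\Big\}
\]
has finite index in $\Z^l$.

Let $\alpha$ be the multidegree of a non-zero multihomogeneous $G'$-invariant on $V=\bigoplus V_i$. Invariance under the center of $\SL(A_j)$ shows that $n_j$ divides $\sum_i\alpha_i|\pi_{ij}|$ for $j\in J_0$. Therefore $\alpha\in\mathsf L$.

Since $\mathsf L$ is free, there is a homomorphism $\sigma:\mathsf L\to\Z^t$ with
\[
\sum_a\sigma(\alpha)_a\,\nu_a=\sum_i\alpha_i\mu_i .
\]
Extend it linearly to $\Q^l\to\Q^t$, and denote the standard bases by $e_i$ and $e'_a$. Let $\Lambda_0\subseteq\Q^t\oplus\Hom(T,\Gm)\oplus\Z$ be the lattice generated by
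\[
\lambda_i=(\sigma(e_i),m_i,1)\quad(1\le i\le l),\qquad\lambda'_a=(e'_a/\deg f_a,0,0)\quad(1\le a\le t).
\]
Define $\mu(y,\cdot,\cdot)=\sum y_a\nu_a$. This map sends the generators to the vectors in the table. Those vectors lie in the sublattice of $\Z^\cB$ where all coordinates along the $[\Omega]$ are divisible by $4$, and they are primitive in it. So the $\lambda_i$ and $\lambda'_a$ are primitive in $\Lambda_0$.

By Lemma \ref{lem:pieces}, $\delta=\sum y_a\nu_a$ for some $y\in\Q^t_{>0}$. Choose a rational $\epsilon>0$ such that $y-\epsilon\,\sigma(e_i)$ has positive entries for all $i$, and put $\chi=(y,0,\epsilon)$. Then $\mu(\chi)=\delta$. Also $\chi\in\Lambda_0\otimes\Q$, because $V$ has a non-constant $T$-invariant.

By \eqref{eq:poly}, $\C[W_0]^{G_1}_{k\chi}$ is spanned by products $g\,f_1^{r_1}\cdots f_t^{r_t}$, where $g\in\C[V]^{G'}$ has multidegree $\alpha$ and
\[
\sum\alpha_im_i=0,\qquad|\alpha|=k\epsilon,\qquad(r_a)_a=ky-\sigma(\alpha).
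\]
The first two conditions say that $g$ is a $G$-invariant of degree $k\epsilon$. Let $k$ be sufficiently divisible. For every such $g\neq0$, the vector $ky-\sigma(\alpha)$ is integral because $\alpha\in\mathsf L$, and it is non-negative by the choice of $\epsilon$. So setting all $f_a=1$ gives isomorphisms
\[
\C[W_0]^{G_1}_{k\chi}\cong\C[V]^G_{k\epsilon},
\]
compatible with products. The two graded rings therefore have the same $\Proj$, and Proposition \ref{prop:select} completes the proof.
\end{proof}

\section{Applications: components and their singularities}\label{sec:app}

Theorem \ref{thm:main} also applies to any quotient of a group $\Gamma\times T\times\prod\SL_{n_j}$, for example to a product of general linear groups. Let $G$ be such a group and $V$ a representation of it.

\begin{cor}\label{cor:char}
\begin{enumerate}
\item The affine quotient $\Spec\C[V]^G$ is isomorphic to a Zariski open subset of some $M_{n,\mathrm v}$.
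\item Suppose $\C[V]^G=\C$. Let $\theta$ be a character of $G$, and let $\C[V]^{G,\theta^k}$ be the space of semi-invariants of weight $\theta^k$. If $V\git_\theta G=\Proj\bigoplus_{k\ge0}\C[V]^{G,\theta^k}$ is non-empty, then it is a connected component of some $M_{n,\mathrm v}$.
\end{enumerate}
\end{cor}

\begin{proof}
(1) The affine quotient is a standard open subset of $\PP(V\oplus\C)\git G$.

(2) The graded ring is finitely generated, and its degree zero part is $\C$. So there is an integer $e>0$ such that the elements of $\C[V]^{G,\theta^k}$ have degree at most $ek$. Let $G\times\Gm$ act on $\C[V][x_0,x_1]$ as follows. The group $G$ fixes $x_0$ and acts on $x_1$ by $\theta^{-1}$. The group $\Gm$ has weight $1$ on $V^*$ and on $x_0$, and weight $-e$ on $x_1$.

The invariants are spanned by the products $g\,x_0^{ek-\deg g}x_1^k$ with $g\in\C[V]^{G,\theta^k}$ homogeneous. Such a product has degree $(e+1)k$. Hence $V\git_\theta G\cong\PP(V\oplus\C^2)\git(G\times\Gm)$, and Theorem \ref{thm:main} applies.
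\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:intro}]
A normal projective toric variety has the form $V\git_\theta G$ with $G$ diagonalizable and $\C[V]^G=\C$ \cite[Chapter 14]{CLS11}. A moduli space of semistable representations of an acyclic quiver has the same form, with $G$ a product of general linear groups \cite{Kin94}. So (1) and (3) follow from Corollary \ref{cor:char}(2).

The GIT moduli space of $r$-dimensional spaces of forms of degree $d$ in $N$ variables is
\[
\PP(\Sym^d\C^N\otimes\C^r)\git(\SL_N\times\SL_r).
\]
Thus (2) and (4) are special cases of Theorem \ref{thm:main}.

Toric singularities and finite quotient singularities occur on affine quotients of representations of diagonalizable groups and of finite groups, respectively. They are therefore covered by Corollary \ref{cor:char}(1).

Finally, by Saltman \cite{Sal84} there is a finite group $\Gamma$ with a representation $V$ such that $V/\Gamma$ is not stably rational. The component $\PP(V\oplus\C)/\Gamma$ is then unirational but not stably rational.
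\end{proof}

\end{document}
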